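\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\jv}{\langle v\rangle}
\DeclareMathOperator{\Div}{Div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Inviscid damping without mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the loss of enstrophy which accompanies inviscid damping in Gevrey spaces can be removed completely by a $C^\infty$ small change of the initial data. For the 2d Euler equation on $\T\times\R$, every rapidly decaying datum covered by the theorem of Bedrossian and Masmoudi is a $C^\infty$ limit of non-shear data whose vorticity converges \emph{strongly} in $L^2$ to that of a shear flow. Such solutions also exist near general monotone shear flows, with no spectral assumption. In particular, non-stationary precompact orbits start arbitrarily close to the Couette flow in every Sobolev space.
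\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main equations}
We study perturbations of a shear flow $(b(y),0)$ for the Euler equation on $\T\times\R$. With velocity $u=(b,0)+\nabla^\perp\psi$, where $\nabla^\perp=(-\partial_y,\partial_x)$, the equation is
\begin{equation}\label{main}
\partial_t\omega+b\,\partial_x\omega-b''\partial_x\psi+\nabla^\perp\psi\cdot\nabla\omega=0,\qquad \Delta\psi=\omega .
\end{equation}
We assume throughout that
\begin{equation}\label{B}
\inf b'>0\qquad\text{and}\qquad b''\text{ is a Schwartz function}.
\end{equation}
Fix any $p\ge2$ and set $\|g\|_s:=\max_{|\gamma|\le s}\sup\langle y\rangle^p|\partial^\gamma g|$. Let $\mathcal X$ be the space of functions with integral zero for which all these norms are finite. By the classical theory, \eqref{main} is globally well posed in $\mathcal X$.

\subsection{Inviscid damping and mixing}
Near the Couette flow $b=y$, the linearized solution is $\omega_0(x-ty,y)$. As Orr \cite{Orr} observed, its velocity tends to a shear flow because the non-shear part of the vorticity escapes to high frequencies. For general monotone flows, linear damping was proved by Wei, Zhang and Zhao \cite{WZZ} in Sobolev spaces and by Jia \cite{Jia} in Gevrey spaces.

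Nonlinear damping was proved by Bedrossian and Masmoudi \cite{BM} near the Couette flow on $\T\times\R$. Their assumptions are $\int\omega_0=0$ and
\begin{equation}\label{BM}
\int|y\,\omega_0|\,dxdy<\epsilon,\qquad \sum_k\int e^{2\lambda|k,\xi|^{\sigma}}|\widehat{\omega_0}(k,\xi)|^2d\xi\le\epsilon^2,
\end{equation}
with $\sigma\in(1/2,1]$, $\lambda>0$ and $\epsilon$ small. For the channel and for general monotone flows see Ionescu--Jia \cite{IJ1,IJ2}, Masmoudi--Zhao \cite{MZ} and He--Iyer--Zhao \cite{HIZ}.

In these theorems the vorticity scatters to a profile $f_\infty$ and converges weakly to the $x$ average of $f_\infty$. The rest of the enstrophy is lost. In \cite{BM} one has $f_\infty=\omega_0+O(\epsilon^2)$, so for a datum such as $\epsilon g(y)\cos x$ almost all of it is lost. These solutions are basic evidence for \v Sver\'ak's conjecture that generic vorticity orbits are not precompact in $L^2$; see \cite[Corollary 1]{BM} and \cite{DE}.

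\subsection{The role of Gevrey regularity}
It is natural to ask which parts of this picture survive for data that are merely smooth and small. Lin and Zeng \cite{LZ} found non-shear steady states near the Couette flow with vorticity small in $H^s$, $s<3/2$ (see also \cite{CL}). They also proved that there are no such steady states or traveling waves for $s>3/2$.

At high regularity, the known obstructions concern growth of norms caused by echoes. Deng and Masmoudi \cite{DM} proved long time instability below Gevrey-2. Deng and Zillinger \cite{DZ} obtained divergence of Sobolev norms of the profile in a linear model; see \cite{Luo} for infinitely many echo cascades in a plasma. These results leave open whether every smooth small non-shear perturbation must mix, that is, lose some enstrophy as $t\to\infty$.

\subsection{The main results}
We show that it need not.

\begin{theorem}\label{thm}
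Assume that either

\emph{(a)} $b$ satisfies \eqref{B} and $\omega_*=0$; or

\emph{(b)} $b=y$, and $\omega_*$ is a Schwartz function with integral zero which satisfies \eqref{BM} with $\epsilon\le\epsilon_0(\lambda,\sigma)$.

\noindent Then for every $s\in\mathbb N$ and $\varepsilon>0$ there is $\omega_0\in\mathcal X$ with
\[
\|\omega_0-\omega_*\|_s\le\varepsilon,\qquad \partial_x\omega_0\not\equiv0,
\]
such that the solution of \eqref{main} has the following properties.

\emph{(i)} There is a function $\omega_\infty(y)$ such that
\begin{equation}\label{strong}
\lim_{t\to\infty}\|\omega(t)-\omega_\infty\|_{L^r(\T\times\R)}=0\qquad\text{for all }1\le r<\infty .
\end{equation}
In particular, $\{\omega(t)\}_{t\ge0}$ is precompact in $L^2$, and $u(t)$ converges in $H^1$ to a shear flow.

\emph{(ii)} The height of the particle starting at $(x,y)$ converges, uniformly, to a limit $y_\infty(x,y)$. Its vorticity is a function of this limit: $\omega_0-b'=(\omega_\infty-b')\circ y_\infty$ almost everywhere.
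\end{theorem}

\begin{remark}
For the Couette flow, \eqref{strong} shows that $\omega_\infty$ is a rearrangement of $\omega_0$. The enstrophy and all other Casimirs therefore pass to the limit. As far as we know, these are the first non-stationary precompact orbits which start close to the Couette flow in $H^s$ for some $s>3/2$.
\end{remark}

\begin{remark}
The velocity of our solutions does converge, and we do not decide whether this can fail for smooth small data. Our data decay at an arbitrary algebraic rate but are not compactly supported. We do not treat boundaries.
\end{remark}

\subsection{Main ideas of the proof}
At late times, take the horizontal velocity $v$ as vertical coordinate. To leading order the reciprocal of the total vorticity, with the sign reversed, is a freely transported density $J(x-tv,v)$. An Orr burst of size $1/T$ at time $T$ gives the particles a kick $v\mapsto v+\kappa(x,v)/T$. This changes the profile by an amount of order one:
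\begin{equation}\label{kick}
J(z,v)\ \longmapsto\ J\big(z+\kappa(z+Tv,v),v\big).
\end{equation}
For a general $\kappa$, the new profile has modes whose critical times lie in the future. They produce much larger bursts, and control of the solution is lost.

Our main observation is that this does not happen when $e^{i(x+\kappa)}$ is a M\"obius transformation of $e^{ix}$. The part of $J$ with positive frequencies in $z$ then stays holomorphic in the unit disc, and \eqref{kick} is composition with an automorphism of the disc. After many such kicks, at widely separated times, the mean of the profile is the harmonic extension of $J$ evaluated along a martingale in the disc. The martingale tends to the boundary, so the profile becomes independent of $z$.

Two further ingredients are needed. First, the burst must come from a change of the data of size $T^{-N}$, with $N$ arbitrary. We use echo chains, as in \cite{DM}, but as controls: small earlier kicks are chosen to cancel every unwanted resonance. This leads to a Toeplitz type equation, which the holomorphic structure lets us solve (Lemma \ref{limit}).

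Second, an approximate solution must be corrected to an exact one for all time, although the Cauchy problem is very unstable. We prescribe initial positions and final velocities of the particles instead. The resulting linearized problem is coercive by Hardy's inequality, with polynomial constants.

Several of the tools are classical. The two-point problem, and its relation to the Hessian of the pressure, go back to Arnold \cite{Ar} and Brenier \cite{Br}. The link between long waves, the Vlasov equation and holomorphic functions comes from the theory of Benney's equations \cite{Za}. High order approximate solutions are used as in Grenier \cite{Gr}, and approximate inverses as in Zehnder \cite{Ze}. The coordinates $v=b(y)$, $z=x-tv$ are used as in \cite{BM,Jia}.

\subsection{Organization and notations}
\begin{itemize}
\item Section \ref{lag} describes scattering solutions in Lagrangian variables.
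\item Section \ref{two} corrects approximate solutions to exact ones.
\item Section \ref{echo}, the main section, realizes one M\"obius kick.
\item Section \ref{final} proves Theorem \ref{thm}.
\item The appendix contains two linear estimates for shear flows.
\end{itemize}

For a function of $(z,v)\in\T\times\R$, we write $\bar g$ for its mean in $z$, $g_{\ne}=g-\bar g$, and $g_\pm$ for its parts with positive and negative frequencies in $z$. The operator $\partial_z^{-1}$ acts on functions of mean zero. We set
\[
\D=\partial_v-t\partial_z,\qquad \{f,g\}=f_zg_v-f_vg_z,\qquad (m_1,m_2)^\perp=(-m_2,m_1),\qquad m\wedge m'=m^\perp\cdot m'.
\]
All constants may depend on $b$ and $p$. Outside section \ref{echo}, $O(\cdot)$ refers to each of the norms $\|\cdot\|_s$ unless we say otherwise.

\section{Scattering solutions in Lagrangian variables}\label{lag}

\subsection{The equations}
We label a particle by its final velocity $v$ and its final phase $z$. For a norm $Z$ on functions of $t\ge0$, put
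\[
\|g\|_{s,Z}:=\max_{|\gamma|\le s}\sup_{z,v}\jv^p\|\partial^\gamma_{z,v}g(\cdot,z,v)\|_Z,\qquad \|g\|_N:=\|g\|_{L^\infty_t}+\|g_t\|_{L^2_t}.
\]
A \emph{configuration} consists of a function $Y_\infty(v)$ and a triple $U=(\alpha(t,z,v),\beta(t,z,v),J(z,v))$ with $J>0$, $\bar J=Y_\infty'$ and $\alpha|_{t=\infty}=0$. We require that, for all $s$,
\begin{equation}\label{norm}
\begin{split}
\|U\|_s&:=\|\jt^2\alpha_t\|_{s,L^2}+\|\jt\beta\|_{s,N}+\|J_{\ne}\|_s<\infty,\\
M_s(U)&:=2+\|U\|_s+\|Y_\infty-b^{-1}\|_s+\sup J^{-1}<\infty.
\end{split}
\end{equation}
Note that $\jt\alpha,\jt\beta_t\in L^2_t$ and $\jt^{3/2}\alpha\in L^\infty_t$. We write $b_\infty=Y_\infty^{-1}$, $B=1/Y_\infty'$, and
\[
\Phi=(X,Y):=(z+tv+\alpha,\ Y_\infty+\beta),\qquad \cJ:=\{X,Y\},\qquad \cK:=\{X,X_t\}+\{Y,Y_t\}.
\]
The \emph{residual} $\E(U)=(\E_1,\E_2)$ is
\begin{equation}\label{res}
\begin{split}
\E_1&:=(\cJ-J)_{\ne}+\overline{YX_z}-Y_\infty=(\D\beta+\{\alpha,Y\}-J)_{\ne}+\overline{\beta+\beta\alpha_z},\\
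\E_2&:=\cK_{\ne}+\overline{\Phi_t\cdot\Phi_z}-v=(\D\alpha_t+\alpha_z+\{\alpha,\alpha_t\}+\{Y,\beta_t\})_{\ne}+\overline{\alpha_t+\alpha_t\alpha_z+\beta_t\beta_z}.
\end{split}
\end{equation}
We measure pairs $e=(e_1,e_2)$ by
\[
\|e\|_s:=\|e_{1,\ne}+\jt\bar e_1\|_{s,N}+\|\jt e_{2,\ne}+\jt^2\bar e_2\|_{s,L^2}.
\]
For fixed $Y_\infty$, the map $\E$ is a quadratic polynomial in $U$. It satisfies tame bounds in these norms, with the loss of one derivative.

For vector fields $m=(m^z,m^v)$ and functions $g$ define
\[
\Div m:=(\operatorname{div}m)_{\ne}+\overline{m^v},\qquad Rg:=(\partial_z^{-1}g_{\ne},\bar g).
\]
Then $\Div Rg=g$, $\cJ-J=\operatorname{div}R\E_1$ and $\cK-1=\operatorname{div}R\E_2$.

We call $U$ a \emph{solution} if $\E(U)=0$. In this case each $\Phi(t)$ is a diffeomorphism with Jacobian $J$, and the circulation of $u=\Phi_t\circ\Phi^{-1}$ along every material loop is constant. So $u$ solves the Euler equation, and
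\begin{equation}\label{vort}
\Omega:=\partial_yu_1-\partial_xu_2=b'-\omega\qquad\text{satisfies}\qquad \Omega\circ\Phi=\cK/\cJ=1/J .
\end{equation}

\begin{lemma}\label{decay}
Every solution satisfies $\alpha_{tt}=O(\jt^{-4})$, $\beta_t=O(\jt^{-2})$ and $\beta_{tt}=O(\jt^{-3})$.
\end{lemma}
\begin{proof}
In the coordinates $(x-tb_\infty(y),b_\infty(y))$, the map $\Phi(t)$ and its inverse have derivatives bounded uniformly in $t$, since $t\beta=O(1)$. Hence $\Omega-b_\infty'=O(1)$ in these coordinates. Lemma \ref{ell} gives $u_2=O(\jt^{-2})$ and $\partial_xu_1=O(\jt^{-1})$. The pressure satisfies $\Delta P=2\det\nabla u=O(\jt^{-2})$ and $\bar P=-\overline{u_2^2}$. So $P=O(\jt^{-4})$, and we conclude from $\Phi_{tt}=-\nabla P\circ\Phi$.
\end{proof}

\subsection{Admissible solutions}
For a function of $t$ let $|g|_*^2:=\sup_{r>0}r\int_r^\infty g^2dt$. Hardy's inequality, in the form given by Muckenhoupt \cite{Mu}, states that
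\begin{equation}\label{hardy}
\|g\xi\|_{L^2}\le2|g|_*\|\xi_t\|_{L^2}\qquad\text{if }\xi(0)=0.
\end{equation}
Define
\[
\q(U):=\sup_{z,v}\frac1J\max\Big(\big|\{X_t,Y\}\big|_*,\ \big|\{Y_t,Y\}\big|_*,\ \Big|\int_t^\infty\{X_t,Y_t\}\Big|_*\Big).
\]
For a solution, the three functions divided by $J$ are $\partial_xu_1$, $\partial_xu_2$ and $\int_t^\infty\det\nabla u$, taken along a trajectory. Since $\{X_t,Y\}=-\beta_z+\{\alpha_t,Y\}$ and $\{X_t,Y_t\}=-\beta_{zt}+\{\alpha_t,\beta_t\}$, the quantity $\q$ is Lipschitz in $\|U\|_1$, with a constant polynomial in $M_1$.

Fix a small $\vartheta=\vartheta(b)>0$, to be determined in section \ref{close}. A solution is \emph{admissible} if
\begin{equation}\label{adm}
\q(U)<1/20\qquad\text{and}\qquad \sup|J-(b^{-1})'|<\vartheta .
\end{equation}
No smallness is required of the derivatives of $J$.

We call $J$, or $U$, \emph{regular} if $\partial_zJ_+$ and $\partial_z^2J_+$ have no common zero and
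\begin{equation}\label{tail}
|\partial_zJ_+|\gtrsim\jv^{-p}\qquad\text{for large }|v|.
\end{equation}
We denote by $\Sigma(J)$ the compact set of those $v$ for which $\partial_zJ_+(\cdot,v)$ has a zero.

Finally, let $H(t)=Y(t)\circ\Phi(0)^{-1}$ be the height of a particle as a function of its initial position. For two solutions put
\[
d_s(U,U'):=\|\omega(0)-\omega'(0)\|_s+\sup_{t,x,y}|H-H'|.
\]

\begin{lemma}\label{start}
In both cases of Theorem \ref{thm}, $\omega_*$ is the initial datum of an admissible solution for which $J_{\ne}$ is a Schwartz function.
\end{lemma}
\begin{proof}
In case (a) take $\alpha=\beta=0$, $Y_\infty=b^{-1}$ and $J=Y_\infty'$.

In case (b), \cite[Theorem 1]{BM} provides a shear flow $b_\infty$ such that $b_\infty-y$, $\jt^2(\bar u_1-b_\infty)$ and $\omega(t,x+tb_\infty(y),y)$ are $O(\epsilon)$ in every $C^s$, uniformly in $t$. As in Lemma \ref{decay}, in the coordinates $(x-tb_\infty,b_\infty)$ we get
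\[
u_1-b_\infty=O(\epsilon\jt^{-1}),\qquad u_2=O(\epsilon\jt^{-2}),\qquad P=O(\epsilon\jt^{-4})\qquad\text{in every }C^s.
\]
Thus particles move a bounded distance in $y$, and $\omega(t)$ decays rapidly in $y$, uniformly in $t$. By interpolation the profile is bounded in the Schwartz class. The same decay rates then hold in that class, without the factor $\epsilon$. For the mean we use $\partial_t\bar u_1=-\partial_y\overline{u_1u_2}$.

The coordinates $(x-tu_1,u_1)$ differ from the preceding ones by $O(\epsilon)$. In them, particles move with the integrable velocity $(t,-1)\partial_xP$. We take their limits as labels $(z,v)$. Then $\alpha,\beta$ satisfy the bounds of Lemma \ref{decay}, with a factor $\epsilon$ in unweighted norms. Put $J=\cJ$. The residual is constant in time and tends to zero, so it vanishes. For small $\epsilon$, \eqref{adm} holds.
\end{proof}

\section{Correction of approximate solutions}\label{two}

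\subsection{The linearized operator}
In this section $Y_\infty$ is fixed. Consider a variation $h=(\xi_1,\xi_2,\dot J)$ of $U$, with $\xi=\nabla\Phi\,\zeta$, and let $G=\nabla\Phi^T\nabla\Phi$. Applying Cartan's formula to the forms $Y\,dX$ and $\Phi_t\cdot d\Phi$ gives
\begin{equation}\label{lin}
d\E(U)h=\Big(\Div(\cJ\zeta)-\dot J,\ \Div\big(\cK\zeta+(G\zeta_t)^\perp\big)\Big).
\end{equation}

For a vector field $m$ put $\hat m=(m^z+tm^v,m^v)$ and $\mathbf m=(\partial_t\hat m_1,\partial_t\hat m_2,\hat m_2)$. Let $\mathbb E$ be the Hilbert space of fields with $m|_{t=0}=0$ and $\Div m=0$, with the norm $\|\mathbf m\|_{L^2_{t,z,v}}$. We have $\nabla\Phi\,m=W\hat m$, where $W=(\Phi_z,\D\Phi)$ is bounded uniformly in $t$. Define
\begin{equation}\label{form}
\fa(m,m'):=\iiint\frac1J\Big[Gm_t\cdot m_t'+\partial_t\hat m_1\,\hat m_2'+\hat m_2\,\partial_t\hat m_1'-\hat m_2\hat m_2'\Big]\,dtdzdv .
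\end{equation}
The last three terms are $-m\wedge m_t'+\partial_t(\hat m_1\hat m_2')$. Also $\nabla\Phi\,m_t=W(\partial_t\hat m_1-\hat m_2,\partial_t\hat m_2)$. So the integrand is $\mathbf m\cdot\mathbb A\mathbf m'$, where the matrix $\mathbb A$ is a polynomial in $W$ and $1/J$.

We write $\fa\ge c$ if $\fa(m,m)\ge c\|\mathbf m\|_{L^2}^2$ on $\mathbb E$. Such a bound is stable under small changes of $U$ in $\|\cdot\|_1$.

\begin{lemma}\label{coer}
There is $C$ with the following property. Suppose that $\q(U)\le1/20$, that $M$ bounds $M_1(U)$, $\jt^3\|\alpha_t\|_1$ and $\jt^2\|\beta_t\|_1$, and that
$\|\E_1\|_1+\|\partial_t\E_1\|_1+\|\E_2\|_1\le M^{-C}\jt^{-3}$ at each time. Then $\fa\ge M^{-C}$. In particular, $\fa$ is coercive at every admissible solution.
\end{lemma}
\begin{proof}
Let $m\in\mathbb E$, $\xi=W\hat m/J$ and $A=\nabla\Phi_t(\nabla\Phi)^{-1}$. Then
\[
\cJ A_{11}=\{X_t,Y\},\quad \cJ A_{21}=\{Y_t,Y\},\quad \cJ\det A=\{X_t,Y_t\},\quad \cJ\operatorname{tr}A=\cJ_t,\quad \cJ(A_{12}-A_{21})=\cK .
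\]
Suppose first that $\E=0$. Then $A^2=-(\det A)I$, and
\[
J^{-2}(Gm_t\cdot m_t-m\wedge m_t)=(\xi_t-A\xi)\cdot(\xi_t-A^T\xi)=|\xi_t|^2-\xi_t\cdot(A+A^T)\xi-\det A\,|\xi|^2 .
\]
The off-diagonal entries of $A+A^T$ are $1/J+2A_{21}$, and the constant $1/J$ contributes a total derivative. We integrate in $t$ for a fixed label, integrating the last term by parts. The boundary terms vanish along a sequence $t\to\infty$, because $\hat m_1=o(t^{1/2})$ and $\hat m_2,\xi_2\in L^2_t$. By \eqref{hardy}, the integral is at least $(1-12\q)\int|\xi_t|^2$.

When $\E\neq0$, the additional terms are bounded by $10^{-3}(|\xi_t|^2+\jt^{-2}|\xi|^2)$ if $C$ is large. So in all cases $\fa(m,m)\ge\frac13\iiint J|\xi_t|^2$.

Since $\det W=\cJ$ and $|W_t|\lesssim M\jt^{-1}$, Hardy's inequality bounds $\|\hat m_t\|_{L^2}$ by a power of $M$ times $\|\xi_t\|_{L^2}$. Finally, $\Div m=0$ implies $\iint m\wedge m_t\,dzdv=0$. Integrating this in time gives $\|\hat m_2\|_{L^2}^2=2\iiint\hat m_2\,\partial_t\hat m_1$. Hence $\|\hat m_2\|_{L^2}\le2\|\partial_t\hat m_1\|_{L^2}$.
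\end{proof}

\subsection{An approximate right inverse}

\begin{lemma}\label{inv}
There is an integer $d\ge2$ with the following property. If $M_{3d}(U)\le M$ and $\fa\ge1/M$, there is a linear map $e\mapsto h$ such that
\begin{gather}
\|h\|_s\le M^{C(s)}\big(\|e\|_{s+d}+M_{s+d}(U)\|e\|_d\big),\label{tame}\\
\|d\E(U)h-e\|_d\le M^C\|\E(U)\|_{3d}\|e\|_{3d}.\label{quad}
\end{gather}
\end{lemma}
\begin{proof}
We solve
\begin{equation}\label{sys}
\Div(J\zeta)=e_1+\dot J,\qquad \Div\big(\zeta+(G\zeta_t)^\perp\big)=e_2 .
\end{equation}

{\bf Step 1.} We first solve a variational problem. By the Lax--Milgram lemma there is $m\in\mathbb E$ with
\begin{equation}\label{weak}
\fa(m+Re_1,m')=-\iiint Re_2\wedge m_t'\qquad\text{for all }m'\in\mathbb E.
\end{equation}
Indeed, by the definition of $\|e\|_s$, this equation has the form $\fa(m,m')=\iiint F\cdot\mathbf m'$, with tame bounds on $\|F\|_{s,L^2}$.

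Let $\varpi=e^{-\epsilon\langle v-v_0\rangle}$. The field $m_\varpi:=\varpi m-(\varpi'\partial_z^{-1}m^v,0)$ belongs to $\mathbb E$, and $\|\mathbf m_\varpi-\varpi\mathbf m\|_{L^2}\le\epsilon\|\varpi\mathbf m\|_{L^2}$. Take $\epsilon=M^{-C}$ and test with $m_{\varpi^2}$. Comparing $\fa(m,m_{\varpi^2})$ with $\fa(m_\varpi,m_\varpi)$ gives $\|\varpi\mathbf m\|_{L^2}\le M^C\|\varpi F\|_{L^2}$.

Translations in $z,v$ preserve $\mathbb E$. So the same bound holds for $\partial^\gamma m$, with $F$ replaced by $\partial^\gamma F-[\partial^\gamma,\mathbb A]\mathbf m$. We multiply by $\langle v_0\rangle^p$ and take the supremum over $v_0$. Induction on $|\gamma|$, interpolation and Sobolev embedding then bound $\|\mathbf m\|_{s,L^2}$ by the right side of \eqref{tame}.

In the rest of the proof, every assertion about a function of $t$ includes such a tame bound for all its derivatives in $z,v$. Each of the finitely many operations below loses a fixed number of derivatives, and this determines $d$.

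{\bf Step 2.} We next recover \eqref{sys}. Put $\zeta'=(m+Re_1)/J$. Test \eqref{weak} with $m'=\nabla^\perp\chi$ for compactly supported $\chi$, and with $m'=(g(t,v),0)$ for compactly supported $g_t$. We find that
\[
c_0:=\Div\big(\zeta'+(G\zeta_t')^\perp\big)-e_2
\]
is independent of $t$ and has mean zero in $z$. It is estimated by averaging over $t\in[0,1]$. Let $c=-\partial_z^{-1}c_0+c_1(v)$, with $c_1=0$ for the moment. Then $\zeta=\zeta'+(c,0)$ and $\dot J=\partial_z(Jc)$ solve \eqref{sys}.

{\bf Step 3.} We now prove decay. We know that $\hat\zeta_t,\zeta^v\in L^2_t$. The first equation of \eqref{sys} shows that $(J\zeta^z)_{\ne}\in N$ and $\overline{J\zeta^z}=\overline{J\hat\zeta_1}-t\bar e_1$. Since $t\zeta^v=\hat\zeta_1-\zeta^z$, we get
\begin{equation}\label{zeta}
\zeta^z_t,\ \jt\zeta^v_t\in L^2_t,\qquad |\zeta^z|+\jt|\zeta^v|\lesssim\jt^\sigma
\end{equation}
with $\sigma=1/2$. If $\hat\zeta_1$ is bounded, then \eqref{zeta} holds with $\sigma=0$. From $\xi_1=\hat\zeta_1+\zeta\cdot\nabla\alpha$ and $\xi_2=\zeta\cdot\nabla Y$ we obtain
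\[
|\xi_1|+\jt|\xi_2|\lesssim\jt^\sigma,\qquad \partial_t\xi_1,\ \jt^{1-\sigma}\partial_t\xi_2\in L^2_t .
\]

By \eqref{lin}, $d\E_2(U)h=e_2+\Div((\cK-1)\zeta)$. We compute the left side from \eqref{res} instead, and find
\begin{equation}\label{ode}
\jt^{1-\sigma}\big[\partial_z(t\partial_t\xi_1-\xi_1)-\partial_v\partial_t\xi_1\big]_{\ne}\in L^2_t,\qquad \jt^{2-\sigma}\,\overline{(1+\alpha_z)\partial_t\xi_1}\in L^2_t .
\end{equation}
If $tg_t-g=F$ and $g=o(t)$, then $g=-t\int_t^\infty F(t')t'^{-2}dt'$. Hence, on $t\geq1$ and for $n\ge0$, $t^nF\in L^2$ implies $t^ng,t^{n+1}g_t\in L^2$. We apply this to $g=\xi_{1,\ne}$, first with $n=0$ and then with $n=1/2$. Together with the second part of \eqref{ode}, this gives $\jt^{3/2}\partial_t\xi_1\in L^2_t$, and shows that $\xi_1$ tends to a function of $v$. We choose $c_1$ to make this limit zero.

Now $\hat\zeta_1$ is bounded. Repeating the argument with $\sigma=0$ gives $\jt^2\partial_t\xi_1\in L^2_t$ and $\jt\xi_2\in N$, which is \eqref{tame}. Finally,
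\[
d\E(U)h-e=\big(\Div((\cJ-J)\zeta),\ \Div((\cK-1)\zeta)\big),
\]
so \eqref{quad} follows from \eqref{zeta} with $\sigma=0$.
\end{proof}

\subsection{Exact solutions}

\begin{proposition}\label{NM}
For each $s$ there are $S$ and $C$ with the following property. Suppose that a configuration $U_0$ satisfies $M_S(U_0)\le M$, $\fa\ge1/M$ and $\|\E(U_0)\|_S\le\varepsilon\le M^{-C}$. Then there is a solution $U$, with the same $Y_\infty$, such that $\|U-U_0\|_s\le\varepsilon^{3/4}$. The same holds for smooth families with a parameter in $\T^2$, if derivatives in the parameter are included in all norms.
\end{proposition}
\begin{proof}
We use the Nash--Moser scheme, and may assume $s\ge3d$. Let $\mathcal S_\lambda$ be a smooth cutoff to frequencies at most $\lambda$ in $(z,v)$. Put $K=100(d+2)$, $\lambda_0=\varepsilon^{-1/K}$ and $\lambda_{n+1}=\lambda_n^{3/2}$. Define $U_{n+1}=U_n+\mathcal S_{\lambda_n}h_n$, where $h_n$ is given by Lemma \ref{inv} at $U_n$ with $e=-\E(U_n)$. The lemma applies as long as $\|U_n-U_0\|_s\le\varepsilon^{3/4}$.

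Let $\varepsilon_n=\|\E(U_n)\|_d$ and $N_n=1+\|U_n-U_0\|_S$. For large $S$, \eqref{tame}, \eqref{quad} and interpolation give, with $A=M^{C(S)}\le\lambda_0/4$,
\begin{gather*}
\|h_n\|_0\le A\varepsilon_n,\qquad\|h_n\|_{S-d-1}\le AN_n,\qquad N_{n+1}\le A\lambda_n^{d+1}N_n,\\
\varepsilon_{n+1}\le A\big(\varepsilon_n^{7/4}+\lambda_n^{2d+2-S}\big)N_n .
\end{gather*}
By induction, $N_n\le\lambda_n^{2d+4}$ and $\varepsilon_n\le\lambda_n^{-K}$. By interpolation, $\|h_n\|_s\le\lambda_n^{-4K/5}$ if $S$ is large. So the iteration continues and converges to a solution.

For any $S'>S$, \eqref{tame} gives $\|U_n\|_{S'}\le C(S',U_0,M)\lambda_n^{2d+4}$ in the same way. Interpolating again, we get convergence in every norm. Parameters are treated like the variable $z$.
\end{proof}

\begin{lemma}\label{generic}
Let $U$ be an admissible solution which satisfies \eqref{tail}, or for which $J_{\ne}$ is a Schwartz function. Then, for any $s$, there are regular admissible solutions $U'$ with $\Sigma(J')$ finite and $d_s(U,U')$ arbitrarily small.
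\end{lemma}
\begin{proof}
Let $g_1=\jv^{-p}\cos z$ and $g_2=\jv^{-p}\sin z$. For $t\ge t_0$ take $h=(0,-t^{-1}\partial_z^{-1}g_i,g_i)$. By \eqref{res} and Lemma \ref{decay}, $e=d\E(U)h$ satisfies
\[
|e_1|+t|\partial_te_1|+t|e_2|\lesssim t^{-1},\qquad |\bar e_1|+t|\partial_t\bar e_1|+|\bar e_2|\lesssim t^{-3}
\]
in all the norms $\|\cdot\|_s$.

Continue $h$ to $[0,t_0]$ by solving $\Div(J\zeta_t)=\Div(\zeta+(G\zeta_t)^\perp)=0$. At each time this elliptic system determines $\zeta_t$ from $\zeta$, with no loss of derivatives in weighted Sobolev spaces. So it is a linear ordinary differential equation. Then $\|e\|_s\lesssim_s t_0^{-1/2}$. For large $t_0$, Lemma \ref{inv} gives $h_i\in\ker d\E(U)$ whose last component is close to $g_i$ in $\|\cdot\|_4$.

Apply Proposition \ref{NM} to $U+\epsilon(h_1\sin c_1+h_2\sin c_2)$, $c\in\T^2$, whose residual is $O(\epsilon^2)$. We obtain a smooth family of admissible solutions $U_c$, within $O(\epsilon^{3/2})$ of these configurations in a norm of high order. For small $\epsilon$ and $c$ near $(\pi/4,\pi/4)$, \eqref{tail} holds, and $c\mapsto\partial_z(J_c)_+(z,v)\in\mathbb C$ is a submersion for each $(z,v)$. By Sard's theorem, for almost every such $c$, zero is a regular value of $(z,v)\mapsto\partial_z(J_c)_+$. This map then has finitely many zeros, and $\partial_z^2(J_c)_+\ne0$ at each of them.
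\end{proof}

\section{M\"obius echoes}\label{echo}

Write $|J|_6=\max_{1\le i\le6}\sup|\partial_z^iJ|$. This section is devoted to the following result.

\begin{proposition}\label{one}
Let $U$ be a regular admissible solution. Let $\nu\in C_c^\infty(\R\setminus\Sigma(J))$ satisfy $0\le\nu\le\vartheta/(1+|J|_6)$, and put $\kappa(x,v)=-2\operatorname{Im}\log(1+\nu(v)e^{ix})$. Given $s$ and $\varepsilon>0$, for all sufficiently large $T$ there is an admissible solution $U^T$ with $d_s(U,U^T)\le\varepsilon$ and
\begin{equation}\label{newJ}
\max_{0\le i\le6}\ \sup\,\jv^p\Big|\partial_z^i\Big[J^T(z,v)-J\big(z+\kappa(z+Tv,v),v\big)\Big]\Big|\le\varepsilon .
\end{equation}
\end{proposition}

The function $\kappa$ has mean zero in $x$, and
\begin{equation}\label{bla}
\mathfrak b:=e^{i(x+\kappa)}=\frac{e^{ix}+\nu}{1+\nu e^{ix}}\qquad\text{has only nonnegative frequencies in }x.
\end{equation}

\subsection{Two-scale functions}
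Let $\tau=t/T$ and
\[
L=T^{1/4},\qquad \mu=T^{c'},\qquad \Lambda=T^{c},\qquad I=[T/\Lambda,\Lambda T],\qquad I_0=[T-L,T+L],
\]
where $0<c\ll c'\ll1$ are absolute constants. The exponents in $\Lambda^C$ and $\mu^C$ are absolute. Implied constants may depend on $U$, on $\nu$ and on the number of derivatives, but not on $T$. Fix a smooth even cutoff $\phi$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$.

Given a vertical coordinate $v$, we use functions $g(t,z,\theta,v)$ on $I\times\T^2\times\R$, evaluated at
\[
z=x-tv,\qquad\theta=Tv+\theta_0 .
\]
Here $\theta_0$ is a parameter, which is set to $0$ in section \ref{close}. The derivative in $v$ at fixed $x$ is $\D=\partial_v+T\partial_\theta-t\partial_z$. On a mode $g_{kj}(t,v)e^{i(kz+j\theta)}$ it acts as $\partial_v+i\eta$, where
\[
\eta=jT-kt .
\]
For $k\ne0$, the frequency $\eta$ vanishes at the critical time $t_{kj}=jT/k$.

In this section $g=O(\delta)$ means that $|\partial^\gamma_{z,\theta,v}g|\le C_\gamma\delta(1+1/\tau)^{C_\gamma}$ for all $\gamma$. Let
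\[
|g(t)|_n:=(1+1/\tau)^n\max_{|\gamma|\le n}\sup\jv^n|\partial^\gamma_{z,\theta,v}g|.
\]
We write $g\in\A(\delta)$ if $\sup_I|g|_n\lesssim_n\delta$ for all $n$, and $g\in\cL(\delta)$ if $\int_I|g|_ndt\lesssim_n\delta$ for all $n$. Both classes are preserved by multiplication by $O(1)$ functions. Since Fourier coefficients decay rapidly, modes with $|k|+|j|\ge\Lambda/4$ are smaller than $\delta$ by any power of $T$.

\subsection{The leading order flow}
Let $\Xi(t,z,v)$ satisfy $\D^2\Xi\approx1$. The formulas
\[
x=z+tv,\qquad y=\D\Xi,\qquad u=(v,\partial_z\Xi)
\]
define a divergence free field. Indeed, $\Xi$ is the Legendre transform in $y$ of minus its stream function. We call $v=u_1$ the \emph{velocity coordinate}. With $a=\partial_tu+u\cdot\nabla u$, the chain rule gives
\begin{equation}\label{leg}
\begin{gathered}
\partial_yu_1=\frac1{\D^2\Xi},\qquad \partial_xu_1=-\frac{\partial_z\D\Xi}{\D^2\Xi},\qquad \det\nabla u=-\frac{\partial_z^2\Xi}{\D^2\Xi},\\
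a_1=\frac{\partial_z\Xi-\partial_t\D\Xi}{\D^2\Xi},\qquad a_2=\partial_t\partial_z\Xi+a_1\partial_z\D\Xi .
\end{gathered}
\end{equation}
For large $t$, the velocity $u$ of the solution $U$ has this form. From now on $\Xi$ denotes the corresponding function. By Lemma \ref{decay}, the coordinates $(z,v)$ differ from the labels by $(O(t^{-2}),O(t^{-3}))$. Using also \eqref{res} and \eqref{vort}, we get
\begin{equation}\label{base}
\begin{gathered}
\D\Xi=Y_\infty+O(t^{-1}),\qquad \D^2\Xi=J+O(t^{-2}),\\
\partial_z\D\Xi=-t^{-1}J_{\ne}+O(t^{-2}),\qquad \partial_z^2\Xi=t^{-2}J_{\ne}+O(t^{-3}).
\end{gathered}
\end{equation}

\emph{The burst.} Put $D_b=\partial_t+b_\infty(y)\partial_x$. We apply Lemma \ref{burst}, with $F=0$ and time $t-T$, to each mode of $B^{-1}\partial_x^{-1}\kappa$, and sum. This gives a function $\chi^c(t,z+\theta,v)$, taken in the coordinate $v=b_\infty(y)$. Let
\[
\xi^c=\nabla^\perp\chi^c,\qquad u^c=\nabla^\perp D_b\chi^c,\qquad \Theta(t,z+\theta,v)=B\xi_2^c .
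\]
Then $u^c$ is supported in $I_0$, while $\Theta=0$ before $I_0$ and $\Theta=\kappa$ after $I_0$. Moreover,
\begin{equation}\label{cell}
\Theta_t=Bu^c_2=O(\langle t-T\rangle^{-2}),\qquad D_bu^c+(Bu_2^c,0)=D_b^2\xi^c,\qquad \int D_b^2\xi_1^c\,dt=\kappa .
\end{equation}

\emph{The kicked profile.} Returning to the velocity coordinate, define
\[
f=J\big(z+\Theta(t,z+\theta,v),v\big),\qquad \ell=-\sum_{k,j}\frac{1-\phi(4\eta/T)}{\eta^2}(f-J)_{kj}e^{i(kz+j\theta)} .
\]
The essential point is that $f-J$ has no resonant modes.

Averaging in $\theta$ at fixed $z+\theta$ shows that $(f-J)_{kk}=0$. For $t\in I_0$, every other mode has $|\eta|\ge T/2$, unless $|k|\ge T/(2L)$. After $I_0$, for $l\ge1$ we have
\[
e^{il(z+\kappa)}=\mathfrak b(z+\theta,v)^le^{-il\theta}.
\]
By \eqref{bla}, the modes of this function have $k\ge0$ and $\eta=-lT-k(t-T)$. Thus $|\eta|\ge T$, and $|\eta|\ge t$ if $k\ne0$. It follows that
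\[
\D\ell=O(T^{-1}),\qquad \partial_z\D\ell=O(t^{-1}),\qquad\partial_z\ell=O(t^{-2}),\qquad \D^2(\Xi+\ell)=f+O(T^{-1}).
\]
Let $u^h$ be the field defined by $\Xi+\ell$. Our leading order flow is
\[
u^0:=u^h+T^{-1}u^c .
\]
It equals $u$ before $I_0$. From now on, $D_t=\partial_t+u^0\cdot\nabla$ and $a=D_tu^0$.

\emph{A fixed coordinate.} We also need a vertical coordinate which is independent of $t$ and $x$. Let $\widetilde Y(\theta,v)=O(1/T)$ be the mean in $z$ of $\D\ell$ after $I_0$. Define $w$ by
\[
y=Y_\infty(w)+\widetilde Y(Tw+\theta_0,w),\qquad\text{and put}\qquad \rho:=dy/dw=Y_\infty'+\D\widetilde Y\approx1 .
\]
Then $w-v=O(1/t)$. The passage from the variables $(z,\theta,v)$ to those built on $w$ adds $(w-v)(-t,T,1)$, and its Jacobian is $\partial w/\partial v\approx1$. So it preserves $O(\delta)$, $\A(\delta)$ and $\cL(\delta)$. In the coordinate $w$ we have $\partial_x=\partial_z$, while $\partial_y=\rho^{-1}\D$ costs at most a factor $\Lambda T$.

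\begin{lemma}\label{lead}
There is a pressure $P^0$ with $a+\nabla P^0\in\cL(T^{-5/4})$. Moreover,
\begin{equation}\label{acc}
a=T^{-1}D_b^2\xi^c+O(LT^{-2})\mathbf 1_{I_0}+O(t^{-3}).
\end{equation}
Give each particle of $u^0$ the label $(z',v')$ which it has for $U$ before $I_0$, and let $\theta'=Tv'+\theta_0$. Then the passage to the variables $(z',\theta',v')$ preserves the three classes, and
\begin{equation}\label{traj}
x=z'+tv'+(\tau-1)_+\kappa(z'+\theta',v')+O(\Lambda T^{-1/2}),\qquad w=v'+O(T^{-1}).
\end{equation}
\end{lemma}
\begin{proof}
In $\partial_z\ell-\partial_t\D\ell$, the terms $k\eta^{-2}(f-J)_{kj}$ cancel. What remains is
\[
-\sum_{j\neq k}(i\eta)^{-1}\big(1-\phi(4\eta/T)\big)\partial_tf_{kj}e^{i(kz+j\theta)}+O(T^{-2})\mathbf 1_{I_0}+O(t^{-3}).
\]
On $I_0$ we have $\D f=-TJ_z(z+\Theta,v)+O(L)$, so $\partial_tf=-T^{-1}\D[\Theta_t(f-\bar J)]+O(L/T)$. The function in brackets has no modes with $j=k$. By \eqref{leg}, up to the errors in \eqref{acc}, the acceleration of $u^h$ is $(T^{-1}\Theta_t(1-\bar J/f),0)$.

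Up to the same errors, adding $T^{-1}u^c$ contributes $T^{-1}[D_bu^c+(u_2^c/f,0)]$. Since $u_2^c=\bar J\Theta_t$, the terms containing $1/f$ cancel. Now \eqref{acc} follows from \eqref{cell}.

For $P^0$ we take the pressure of $U$, regarded as the same function of the velocity coordinates $(t,z,v)$, plus $T^{-1}$ times the pressure of Lemma \ref{burst}. The terms of $a+\nabla P^0$ which contain neither $\ell$ nor $\chi^c$ cancel exactly. So this function decays rapidly in $v$ and vanishes before $I_0$. Its size in $L^1_t$ is $(TL)^{-1}+L^2T^{-2}\lesssim T^{-5/4}$.

The same computation gives $D_tv=T^{-1}\Theta_t+O(LT^{-2})\mathbf 1_{I_0}+O(t^{-3})$. We also have $D_t(z+\theta)=O(1/T)$ on $I_0$, and $D_tz=-tD_tv$ off $I_0$. Therefore, in the variables $(z+\Theta,\theta-\Theta,v-\Theta/T)$, the particles move after time $T-L$ with a velocity of size $T^{-1/2}$ in $L^1_t$, together with all derivatives. So these variables equal $(z',\theta',v')+O(T^{-1/2})$, the error in the last component being $O(T^{-3/2})$. This gives \eqref{traj}.
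\end{proof}

\subsection{The limiting control problem}
We now study the effect of small kicks at the critical times, in the limit $T\to\infty$. In this subsection we drop the primes from the labels. On $\T^2$ we use the normalized $L^2$ product and the bracket $[f,g]=f_zg_\theta-f_\theta g_z$. In accordance with \eqref{traj}, let
\[
X_\tau=z+\tau\theta+(\tau-1)_+\kappa(z+\theta,v),\qquad e_{kj}=\exp(ikX_{j/k})\qquad(k,j\ge1).
\]
A sequence $h=(h_{kj}(v))_{k,j\ge1}$ is \emph{rapid} if all its Schwartz seminorms decay rapidly in $(k,j)$. We identify $h$ with $\sum h_{kj}e_{kj}$, and write $h_{<\tau}$ and $h_{\ge\tau}$ for the parts with $j/k<\tau$ and $j/k\ge\tau$.

\begin{lemma}\label{limit}
The map
\[
(\mathcal Th)_{kj}:=\big\langle J\,[\,2\operatorname{Re}h_{<j/k},X_{j/k}],\ e_{kj}\big\rangle
\]
has a continuous linear right inverse on rapid sequences.
\end{lemma}
\begin{proof}
{\bf Step 1.} We first locate the spectra. Put $x=z+\theta$, $\theta^-=\theta$ and $\theta^+=\theta+\kappa(x,v)$. Both frames $(x,\theta^\pm)$ preserve the bracket and the measure. We denote the frequencies in either frame by $(k,m)$; the index $m$ does not depend on the frame.

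With $m=j-k$, we have $e_{kj}=e^{i(kx+m\theta^-)}$ if $m\le0$, and $e_{kj}=e^{i(kx+m\theta^+)}$ if $m\ge0$. So the $e_{kj}$ are orthonormal. Let $\Pi$ be the orthogonal projection on their span. It maps Schwartz functions to rapid sequences.

Since $e^{iz}=e^{ix}e^{-i\theta^-}=\mathfrak b\,e^{-i\theta^+}$, \eqref{bla} implies three facts.
\begin{enumerate}
\item In both frames, $J_+$ has spectrum in the cone $\Gamma=\{k\ge0,m<0\}$, and $J_-$ has spectrum in $-\Gamma$.
\item If $j\le k$, then $e_{kj}=e^{ijx}e^{i(k-j)z}$ has spectrum in $\{k\ge1,m\le0\}$ in the frame $+$.
\item Every $e_{kj}$ lies in the space $\mathcal M$ of functions of $(z,\theta)$ with only positive frequencies in $\theta$. For $m>0$ this follows from $e_{kj}=e^{ikx}\mathfrak b^me^{-imz}$.
\end{enumerate}

{\bf Step 2.} We claim that
\begin{equation}\label{toep}
(\mathcal Th)_{kj}=\frac ik\big\langle[J_-,h],e_{kj}\big\rangle .
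\end{equation}
Let $\tau=j/k$. Integration by parts gives $(\mathcal Th)_{kj}=\frac ik\langle[J,2\operatorname{Re}h_{<\tau}],e_{kj}\rangle$. The complex conjugate of $h_{<\tau}$ does not contribute, by (3).

Use the frame $-$ if $\tau\le1$, and the frame $+$ otherwise. The linear form $(k',m')\mapsto m'-k'(\tau-1)$ vanishes at the frequency of $e_{kj}$. By (1) and (2), it is negative on the spectra of $J_+$ and $h_{<\tau}$. Hence $\langle[J_+,h_{<\tau}],e_{kj}\rangle=0$.

The form is positive on the spectrum of $J_-$. It is nonnegative on that of $h_{\ge\tau}$, except possibly for the terms with $m'>0$ when $\tau\le1$. For those terms, the bracket with $J_-$ has positive index $m$, while $e_{kj}$ has $m\le0$. Hence $\langle[J_-,h_{\ge\tau}],e_{kj}\rangle=0$, and \eqref{toep} follows.

{\bf Step 3.} It remains to solve $\Pi[J_-,h]=r$ for a rapid $r$. It suffices to find a Schwartz function $g\in\mathcal M$ with $\Pi[J_-,g]=r$, and to put $h=\Pi g$. Indeed, the part of $\mathcal M$ with $m\le0$ is spanned by the $e_{kj}$ with $j\le k$. So $g-\Pi g$ has spectrum in $-\Gamma$ in the frame $+$. By (1), so does $[J_-,g-\Pi g]$, which is therefore annihilated by $\Pi$.

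We have $[J_-,g]=\partial_zJ_-\,\partial_\theta g$. The problem is local in $v$, so we may use a partition of unity. Away from $\Sigma(J)$, take $g=\partial_\theta^{-1}r/\partial_zJ_-$. This is a Schwartz function by \eqref{tail}.

Near $v_0\in\Sigma(J)$ we have $\kappa=0$, and $\partial_zJ_-(\cdot,v_0)$ has simple zeros $z_1,\dots,z_n$. We use the Malgrange--Mather division theorem \cite[Section 7.5]{Ho}. Near $(z_i,v_0)$, it writes any smooth function, linearly and continuously, as a smooth multiple of $\partial_zJ_-$ plus a remainder depending only on $v$. At $v_0$, the remainders of $1,e^{-iz},\dots,e^{-i(n-1)z}$ form an invertible Vandermonde matrix. So for $v$ near $v_0$ we can write
\[
\partial_\theta^{-1}r=g\,\partial_zJ_-+\sum_{l=0}^{n-1}r_l(\theta,v)e^{-ilz}
\]
with $g\in\mathcal M$ smooth. The last sum and its $\theta$ derivative are annihilated by $\Pi$, because $e_{kj}=e^{i(kz+j\theta)}$ here.
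\end{proof}

\subsection{The linearized equation around the leading order flow}

\begin{lemma}\label{step}
For real $r\in\cL(\delta)$ there are a pressure $P$ and a divergence free field $u'$, vanishing at $t=T/\Lambda$, such that
\[
u'\in\A(\mu^C\delta),\qquad u_2'\in\cL(\mu^C\delta),\qquad D_tu'+u'\cdot\nabla u^0+\nabla P+r\in\cL(\Lambda^C\delta/\mu).
\]
\end{lemma}
\begin{proof}
We use the coordinate $w$, and omit factors $\Lambda^C$ throughout the proof. We look for $u'=D_t\xi-\xi\cdot\nabla u^0$ with $\operatorname{div}\xi=0$. Then $\operatorname{div}u'=0$, and
\begin{equation}\label{jac}
D_tu'+u'\cdot\nabla u^0=D_t^2\xi-\xi\cdot\nabla a .
\end{equation}

{\bf Step 1.} In this step we choose the horizontal displacement. Fix $\sigma\in C_c^\infty(-1,1)$ with integral one. For a rapid sequence $h$ of size $\delta$, define the pressure kicks
\[
Q=2\operatorname{Re}\sum_{1\le k,j\le\Lambda/4}\sigma(t-t_{kj})h_{kj}(w)e^{i(kz+j\theta)} .
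\]
On the support of each term, $|\eta|\le k$ and $1/\tau\le2k$. So $\nabla Q\in\cL(\delta)$. Let $g$ solve
\begin{equation}\label{g}
D_t^2g-g\,\partial_xa_1=\partial_xQ-r_1,\qquad g=D_tg=0\quad\text{at }t=T/\Lambda .
\end{equation}
In the labels this is an ordinary differential equation. By \eqref{acc} and Lemma \ref{burst}, $\int t|\partial_xa_1|dt\lesssim1$, together with all derivatives. Hence
\begin{equation}\label{gb}
g\in\A(T\delta),\qquad D_tg\in\A(\delta),\qquad D_t^2g\in\cL(\delta).
\end{equation}
We claim that $h$ can be chosen so that $G:=\rho g$ is small at resonance:
\begin{equation}\label{nores}
\text{the sequence }G_{kj}(t_{kj},\cdot),\ t_{kj}\in I,\ \text{ is rapid of size }\delta\text{, rather than }T\delta .
\end{equation}

By \eqref{cell} and \eqref{acc}, along a trajectory $\partial_xa_1$ is $O(t^{-3})$ off $I_0$, and its integral over $I_0$ is $T^{-1}(\kappa_x+O(T^{-1/2}))$. So the Green's function of \eqref{g}, from time $\tau'T$ to time $\tau T\ge\tau'T$, is
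\[
T\big(\tau-\tau'+(\tau-1)_+(1-\tau')_+\kappa_x\big)+O(T^{1/2})=T[X_{\tau'},X_\tau]+O(T^{1/2}).
\]
By \eqref{traj}, $e^{i(kz+j\theta)}=e_{kj}(z',\theta')(1+O(T^{-1/2}))$ for $|t-t_{kj}|\le1$ and $k,j\le\Lambda$. Thus $Q$ contributes $T[2\operatorname{Re}h_{<\tau},X_\tau]+\A(T^{1/2}\delta)$ to $g$.

Since the flow preserves area, $\rho\,dzd\theta dw=J\,dz'd\theta'dv'$. Also $w=v'+O(1/T)$. Hence $Q$ contributes $T(\mathcal Th)_{kj}$ to $G_{kj}(t_{kj})$, up to a rapid sequence of size $T^{1/2}\delta$. By Lemma \ref{limit}, we can therefore reduce the resonant values by a factor $T^{-1/2}$. Doing so three times gives \eqref{nores}.

{\bf Step 2.} In this step we complete $g$ to a divergence free field. Write
\[
D_t=\partial_t+\tilde u\,\partial_z+\rho^{-1}u^0_2\D,\qquad\tilde u=u_1^0-w .
\]
Both $\tilde u$ and $u^0_2$ are $O(1/T)$, and $u_2^0$ and $a$ have size $1/T$ in $L^1_t$. So $D_t-\partial_t$ maps $\A(\delta)$ to $\A(\delta)\cap\cL(\delta)$.

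Let $\W(\delta)$ be the class of $F\in\A(\delta)$ with $\partial_tF\in\cL(\delta)$, or equivalently $D_tF\in\cL(\delta)$. Multiplication by $T\tilde u$ or by $Tu_2^0$ preserves $\W(\delta)$. Let $\W^2(\delta)$ be the class of $F$ with $F,\partial_tF\in\W(\delta)$. For such $F$ we have $D_tF\in\W(\delta)\cap\cL(\delta)$.

Since $\operatorname{div}u^0=0$,
\begin{equation}\label{cons}
\partial_tG=G^1+\D G^2,\qquad G^1=\rho D_tg-\partial_z(\rho\tilde ug),\qquad G^2=-u_2^0g .
\end{equation}
By \eqref{gb}, $G^1\in\W(\delta)$ and $G^2\in\W(\delta)\cap\cL(\delta)$.

We claim that for $k\ne0$ the coefficients $\langle\eta\rangle^{-1}G_{kj}$ satisfy the bounds of $\A(\delta)$. If $|\eta|\ge T/2$ or $j=0$, this follows from $G\in\A(T\delta)$. Otherwise $t\approx t_{kj}$ and $1/\tau\le2|k|$. If $t_{kj}\in I$, we integrate \eqref{cons} from $t_{kj}$ and use \eqref{nores}. If not, then $|k|+|j|\ge\Lambda$ and the claim is trivial.

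Now let $m(\D)$ be a smooth Fourier multiplier of order $-1$ in $w$, at fixed $x$. On the mode $(k,j)$ it gains a factor $\langle\eta\rangle^{-1}$. Each time derivative of its symbol gains a further factor $k\langle\eta\rangle^{-1}$. We differentiate twice, using \eqref{cons}, the claim above, and $\int_I\langle\eta\rangle^{-1}dt\lesssim\log T$. This shows that $m(\D)G_{\ne}\in\W^2(\delta)$. Put
\[
n=\frac{\phi(-i\D)G_{\ne}}{Y_\infty'},\qquad \chi=\D^{-1}\big(1-\phi(-i\D)\big)G_{\ne}-\widetilde Yn,\qquad \xi=(\bar g+\partial_y\chi,-\partial_x\chi).
\]
Then $\chi$, and $\D^in$ for each $i\ge0$, belong to $\W^2(\delta)$. Since $\rho=Y_\infty'+\D\widetilde Y$, we have
\[
\xi_1=g-n-\rho^{-1}\widetilde Y\D n .
\]
The field $u'$ corresponding to $\xi$ lies in $\A(\delta)$, and $u_2'\in\cL(\delta)$.

We have $D_t^2n=\partial_t^2n+\cL(\delta/T)$. By \eqref{acc}, $\partial_ya_1$ has size $T^{-1/2}$ in $L^1_t$. Therefore \eqref{g} gives
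\begin{equation}\label{rem}
D_t^2\xi-\xi\cdot\nabla a-\nabla Q+r=(-\partial_t^2n,\ \rho^{-1}F)+\cL(T^{-1/2}\delta),\qquad F\in\cL(\delta).
\end{equation}

{\bf Step 3.} In this step we remove the main term of \eqref{rem}. Let $F^{\rm lo}$ be obtained from $F_{\ne}$ by multiplying each mode by $\phi(\eta/\mu)$. Define $(\partial_t^2n)^{\rm lo}$ in the same way. Since $\D\partial_t^2n\in\cL(\delta)$, we have $\partial_t^2n-(\partial_t^2n)^{\rm lo}\in\cL(\delta/\mu)$.

The field $(0,\bar F/\rho)$ is a gradient. Up to an error in $\cL(\delta/\mu)$, the field $(0,F_{\ne}/\rho-F^{\rm lo}/Y_\infty')$ is the gradient of
\[
\sum_{k\ne0,\,j}\frac{1-\phi(\eta/\mu)}{i\eta}F_{kj}e^{i(kz+j\theta)}-\frac{\widetilde YF^{\rm lo}}{Y_\infty'} .
\]
We are left with the force $(-(\partial_t^2n)^{\rm lo},F^{\rm lo}/Y_\infty')\in\cL(\delta)$. Its mode $(k,j)$ is supported in $|\eta|\le2\mu$, and we may discard the modes with $|k|+|j|\ge\Lambda/4$.

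The phase of this mode is $k(x-(t-t_{kj})w)+j\theta_0$. So we may replace $w$ by $b_\infty(y)=w+O(1/T)$, at the cost of an error in $\cL(\mu\delta/T)$. We cancel each mode using Lemma \ref{burst}, with time $t-t_{kj}$, with $h=0$, and with $\mu^2$ in place of $L$. Let $\xi'$ be the sum of the resulting displacements. The error in that lemma has size $\mu\delta\cdot\mu^{-2}=\delta/\mu$ in $L^1_t$.

The functions $\nabla^i\xi'$ and $\nabla^iD_b\xi'$, $i\le2$, lie in $\A(\mu^C\delta)\cap\cL(\mu^C\delta)$. Every term of $(D_t^2-D_b^2)\xi'$ contains a factor $u^0-(b_\infty,0)$ or $a$. By \eqref{acc}, $\nabla a$ has size $T^{-1/2}$ in $L^1_t$. Hence
\[
D_t^2\xi'-\xi'\cdot\nabla a-D_b^2\xi'\in\cL(\mu^CT^{-1/2}\delta).
\]
By \eqref{jac}, the field $u'$ corresponding to $\xi+\xi'$ has the required properties.
\end{proof}

\subsection{Proof of Proposition \ref{one}}\label{close}
Let $N$ be a large integer, to be chosen last. We call a quantity \emph{negligible} if it can be made $O(T^{-N})$, in any prescribed finite number of weighted norms, by taking enough steps in the finite iterations below. Constants may depend on $N$. The powers of $T$ in upper bounds do not.

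{\bf Step 1.} We construct an approximate solution on $[0,T_1]$, where $T_1=\Lambda T$. Choose $c'$ and $c$ so that $\mu^C\le T^{-5/4+13/10}=T^{1/20}$ and $\Lambda^C\le\mu^{1/2}$ in Lemma \ref{step}. We apply that lemma repeatedly, starting from the residual of Lemma \ref{lead}. The sum $u''$ of the corrections satisfies
\begin{equation}\label{corr}
u''\in\A(T^{-6/5}),\qquad u_2''\in\cL(T^{-6/5}).
\end{equation}
If the current residual is in $\cL(\delta)$, the new quadratic terms $u''\cdot\nabla u'+u'\cdot\nabla u''+u'\cdot\nabla u'$ are in $\cL(\Lambda T\cdot T^{-6/5}\mu^C\delta)$. So each step gains a factor $\mu^{-1/2}$.

Put $\theta_0=0$. Let $u^*=u^0+u''$ on $I$, and $u^*=u$ on $[0,T/\Lambda]$. After finitely many steps, $u^*$ solves the Euler equation up to a force which is negligible in $L^1_t$. In the labels of Lemma \ref{lead}, $u''$ is a vector field of size $\Lambda^CT^{-1/5}$ in $L^1_t$. So the derivatives of the flow of $u^*$, and of its inverse, are bounded by powers of $T$.

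{\bf Step 2.} We continue it to $t=\infty$. Write $g=O_T(\delta)$ if $|\partial_z^i(T^{-1}\partial_v)^lg|\lesssim\delta\jv^{-p}$ for all $i,l$. Consider data $\mathsf d=(\mathsf d_1(v),\mathsf d_2(z,v))=O_T(1)$ with $\bar{\mathsf d}_2=0$. Put $Y^*_\infty=Y_\infty+\mathsf d_1/T$ and $J^*=(Y_\infty^*)'+\mathsf d_2$. With $Y=Y^*_\infty+\beta$, the equations $\E=0$ follow from
\begin{align*}
\beta&=t^{-1}\partial_z^{-1}\big(\beta_v+\{\alpha,Y\}-J^*\big)_{\ne}-\overline{\beta\alpha_z},\\
\alpha&=-t\int_t^\infty\partial_z^{-1}\big(\alpha_{tv}+\{\alpha,\alpha_t\}+\{Y,\beta_t\}\big)_{\ne}\frac{dt'}{t'^2}+\int_t^\infty\overline{\alpha_t\alpha_z+\beta_t\beta_z}\,dt' .
\end{align*}
We iterate these formulas on $t\ge T_1$, starting from zero and updating $\beta$ before $\alpha$. All iterates satisfy $\beta=O_T(t^{-1})$ and $\alpha=O_T(t^{-2})$, also after applying powers of $t\partial_t$. Successive differences gain a factor $T/t\le t^{-c/2}$. After finitely many steps we obtain a map $\Phi^{\mathsf d}$ whose residual is negligible, even with the weight $t^3$.

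We next match at time $T_1$. For a velocity field with $\partial_yu_1\approx1$, write $y=\mathcal Y(z,v)$ in the coordinates $v=u_1$, $z=x-T_1v$. Call
\[
\big(T(\overline{\mathcal Y}-Y_\infty),\ (\D\mathcal Y)_{\ne}\big)
\]
its \emph{trace}. By \eqref{corr}, the trace $\mathsf d^*$ of $u^*$ is $O_T(1)$, and for this field $\D\mathcal Y=f+O_T(\Lambda T^{-1/5})$.

For the velocity of $\Phi^{\mathsf d}$, the coordinates $(z,v)$ differ from the labels by $(\alpha-t\alpha_t,\alpha_t)$. So $\mathcal Y=Y+O_T(T_1^{-3})$, and the trace is $\mathsf d+O_T(T^{-2})$. The remainder is Lipschitz in $\mathsf d$ with constant $O(T^{-2})$, with a finite loss of derivatives. Finitely many steps of the iteration $\mathsf d\mapsto\mathsf d+\mathsf d^*-\operatorname{trace}(\Phi^{\mathsf d})$ therefore make the difference of the two traces negligible. They also give
\begin{equation}\label{Jstar}
J^*=f(T_1)+O_T(\Lambda T^{-1/5}).
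\end{equation}

If $g=O_T(1)$ and $(\D g)_{\ne}$ is negligible, then $g_{\ne}$ is negligible. This follows by iterating $g_{\ne}=(T_1\partial_z)^{-1}(\partial_vg-\D g)_{\ne}$. Hence the two functions $\mathcal Y$, and so the two horizontal velocities, differ negligibly. Both fields have negligible divergence. So the same observation shows that the difference of the vertical velocities has negligible gradient.

Define $\Phi^*=\Phi^{\mathsf d}$ for $t\ge T_1$, and continue it to $[0,T_1]$ by the flow of $u^*$. Together with $Y^*_\infty$ and $J^*$, this is a configuration $U^*$. By \eqref{res}, the jump of $\E_2$ at $T_1$ involves only the jump of $X_t$ and the gradient of the jump of $Y_t$. So it is negligible. On $[0,T_1]$, $\E_1$ is constant, because $u^*$ preserves area and has no net vertical flux. By Kelvin's theorem, $\E_2$ changes there only through the negligible force. Thus $\E(U^*)$ is negligible, also in the sense required in Lemma \ref{coer}. The quantities $M_S(U^*)$, $\jt^3\|\alpha_t\|_1$ and $\jt^2\|\beta_t\|_1$ are $O(T^{C(S)})$.

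{\bf Step 3.} We estimate $\q(U^*)$. Let $g$ be one of the functions $\partial_xu_1$, $\partial_xu_2$, $\int_t^\infty\det\nabla u$, along a trajectory of $\Phi^*$. We claim that for $t\ge T^{1/2}$
\begin{equation}\label{qq}
|g|\le C_b\vartheta/t+g',\qquad |g'|_*=o(1)\quad\text{as }T\to\infty,
\end{equation}
where $C_b$ depends only on $b$.

Off $I_0$, we use \eqref{leg}, \eqref{base} and the bound $|\eta|\ge t$ for $k\ne0$. They give $\partial_xu_2^0=O(t^{-2})$ and
\[
t|\partial_xu_1^0|+t^2|\det\nabla u^0|\le C_b\Big(|J_{\ne}|+\sum_{k,j} k^2|(f-J)_{kj}|\Big)+o(1)\le C_b'\big(\vartheta+\nu|J|_6\big)+o(1).
\]
On $I_0$, all three functions are $O(1/T)$, which contributes $O((L/T)^{1/2})$ to $|g'|_*$. There we also have $\det\nabla u^0=-(fT)^{-1}\partial_xu_2^c+O(T^{-2})$, and $f$ is constant along trajectories up to $o(1)$. So
\[
\int_{I_0}\det\nabla u^0\,dt=-(fT)^{-1}\bar J\kappa_x+o(1/T),\qquad |\kappa_x|\le4\vartheta .
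\]
By \eqref{corr}, $u''$ contributes $O(\Lambda^CT^{-1/5})$ to $|g'|_*$. For $t\ge T_1$ we use $t\beta_z=-J^*_{\ne}+o(1)$. This proves \eqref{qq}.

On $[0,T/\Lambda]$, $g$ differs from the corresponding function for $U$ by $O(\Lambda^C/T)$. So the difference is $O(\Lambda^CT^{-1/2})$ in $L^2(0,\infty)$. In the definition of $|g|_*$ we consider $r\le T^{1/2}$ and $r\ge T^{1/2}$ separately, and obtain
\[
\q(U^*)\le\max\big(\q(U),C_b\vartheta\big)+o(1).
\]
We now fix $\vartheta\le\frac12\min(1,\inf1/b')$ so that $C_b\vartheta<1/20$. For large $T$, $U^*$ then satisfies \eqref{adm} with a margin independent of $T$.

{\bf Step 4.} By Lemma \ref{coer}, $\fa\ge T^{-C}$ at $U^*$. Choose $N$ large in terms of $s$. Proposition \ref{NM} gives an admissible solution $U^T$ which differs negligibly from $U^*$. The bound \eqref{newJ} follows from \eqref{Jstar}.

Since $u^*(0)=u(0)$, \eqref{vort} shows that the initial vorticities of $U^T$ and $U$ differ negligibly. The flows of $U^*$ and $U$ agree until time $T/\Lambda$. Afterwards, both move particles vertically by $O(\Lambda^C/T)$. Hence $d_s(U,U^T)\to0$, and the proposition is proved. \qed

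\section{Proof of the main theorem}\label{final}

We first show that finitely many kicks remove almost all the dependence of the profile on $z$.

\begin{lemma}\label{mart}
Let $U$ be a regular admissible solution. For any $s$ and $\varepsilon>0$ there is a regular admissible solution $U'$ with $d_s(U,U')\le\varepsilon$ and $\|(1/J')_{\ne}\|_{L^2}\le\varepsilon$.
\end{lemma}
\begin{proof}
By Lemma \ref{generic}, we may assume that $\Sigma(J)$ is finite. For automorphisms $\mathsf M_v$ of the unit disc, write $J\circ\mathsf M$ for the function $J(\arg\mathsf M_v(e^{iz}),v)$. Its part with positive frequencies is $J_+\circ\mathsf M$, up to a function of $v$. So $\Sigma(J\circ\mathsf M)=\Sigma(J)$, and the zeros stay simple. By \eqref{bla}, the change of profile in \eqref{newJ} is composition with
\[
\mathsf m_a(\zeta)=\frac{\zeta+a}{1+\bar a\zeta},\qquad a=\nu(v)e^{-iTv},
\]
where the bar now denotes complex conjugation.

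Let $\varepsilon'>0$ be small. Choose a compact set $K\subset\R\setminus\Sigma(J)$ with $\int_{\R\setminus K}\jv^{-2p}dv\le\varepsilon'$. As $|\mathsf M_v(0)|\to1$, the distribution of $\mathsf M_v(e^{iz})$ concentrates at one point. So there is $r<1$ such that
\begin{equation}\label{conc}
\|(1/(J\circ\mathsf M))_{\ne}(\cdot,v)\|_{L^2(\T)}^2\le\varepsilon'/|K|\qquad\text{if }v\in K\text{ and }|\mathsf M_v(0)|^2\ge r .
\end{equation}

Take smooth cutoffs $\varphi_1,\varphi_2$ with values in $[0,1]$. Let $\varphi_1\in C_c^\infty(\R\setminus\Sigma(J))$ equal $1$ on $K$. Let $\varphi_2=1$ on $[0,r]$ and $\varphi_2=0$ on $[(1+r)/2,1]$. Starting from $\mathsf M^0=\mathrm{id}$, define
\[
\zeta_n(v)=\mathsf M^n_v(0),\qquad \nu_n(v)=\nu_*\varphi_1(v)\varphi_2(|\zeta_n(v)|^2),\qquad \mathsf M_v^{n+1}=\mathsf M_v^n\circ\mathsf m_{\nu_n(v)e^{-iT_nv}} .
\]
For $\nu_*\le1/2$, the points $\zeta_n$ stay in a compact subset of the disc which depends only on $r$. So $|J\circ\mathsf M^n|_6\le C_0$, independently of $n$, of $\nu_*$ and of the times $T_n$. Fix $\nu_*=\vartheta/(2+C_0)$.

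By Parseval's identity and $|(\mathsf M^n_v)'(0)|=1-|\zeta_n|^2$,
\[
\frac1{2\pi}\int_\T|\mathsf M^n_v(\nu_ne^{-i\theta})|^2d\theta\ge|\zeta_n|^2+\nu_n^2(1-|\zeta_n|^2)^2 .
\]
By the Riemann--Lebesgue lemma, as $T_n\to\infty$,
\[
\int_K|\zeta_{n+1}|^2dv\ge\int_K|\zeta_n|^2dv+\nu_*^2(1-r)^2\,\big|\{v\in K:|\zeta_n|^2\le r\}\big|-o(1).
\]
The left side is at most $|K|$. So, if each $T_n$ is large enough, the set $\{v\in K:|\zeta_n|^2\le r\}$ has measure at most $\varepsilon'$ for some $n\le n_0$. Here $n_0$ depends only on $K,r,\nu_*,\varepsilon'$. For this $n$, \eqref{conc} gives $\|(1/(J\circ\mathsf M^n))_{\ne}\|_{L^2}^2\lesssim_J\varepsilon'$.

Finally, apply Proposition \ref{one} successively with the amplitudes $\nu_n$, taking each $T_n$ large enough for both purposes. Each later composition multiplies the error in \eqref{newJ} by at most an absolute constant, and there are at most $n_0$ steps. So the true profiles stay as close to $J\circ\mathsf M^n$ as we wish, in the norm of \eqref{newJ}. In particular they are regular, their sets $\Sigma$ avoid $\operatorname{supp}\varphi_1$, and their norms $|\cdot|_6$ are at most $C_0+1$. Thus the proposition applies at every step, and the last solution is the required $U'$.
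\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
By Lemmas \ref{start} and \ref{generic}, there is a regular admissible solution $U^0$ whose initial datum is within $\varepsilon/2$ of $\omega_*$ in $\|\cdot\|_s$. This datum is not a shear flow, since $J^0_{\ne}\not\equiv0$.

Lemma \ref{mart} gives regular admissible solutions $U^n$, $n\ge1$, with
\[
\|(1/J^n)_{\ne}\|_{L^2}\le2^{-n},\qquad d_{s+n}(U^{n-1},U^{n})\le\delta_{n-1}.
\]
Each $\delta_n\le\delta_{n-1}/2$ may be chosen after $U^n$ is known. The initial data converge in $\mathcal X$ to some $\omega_0$. If $\delta_0$ is small, then $\|\omega_0-\omega_*\|_s\le\varepsilon$ and $\partial_x\omega_0\not\equiv0$.

Let $\omega$ be the solution with datum $\omega_0$, let $\Omega=b'-\omega$, and let $H$ be its height function. By continuous dependence on bounded time intervals,
\begin{equation}\label{heights}
|H(t)-H^n(t)|\le2\delta_n\qquad\text{for all }t\ge0.
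\end{equation}
Each $H^n(t)$ converges uniformly to $y^n_\infty=Y_\infty^n\circ\Phi^n(0)^{-1}$. Hence $H(t)$ converges uniformly to some $y_\infty$.

Define $\Omega_n(y)=\overline{1/J^n}(b^n_\infty(y))$. By \eqref{vort}, $\|\Omega^n(0)-\Omega_n\circ y_\infty^n\|_{L^2}\lesssim2^{-n}$, where $\Omega^n$ belongs to $U^n$. We have $|\Omega_n'(y)|\le C_n\langle y\rangle^{-p}$, and we require $\delta_n\le2^{-n}/(1+C_n)$. The flow preserves area and transports $\Omega$. So \eqref{heights} gives
\begin{equation}\label{end}
\limsup_{t\to\infty}\|\Omega(t)-\Omega_n\|_{L^2}=\limsup_{t\to\infty}\|\Omega(0)-\Omega_n\circ H(t)\|_{L^2}\lesssim2^{-n}.
\end{equation}
Therefore $\omega(t)$ converges in $L^2$ to $\omega_\infty=\lim_n(b'-\Omega_n)$, which depends only on $y$.

Particles move a bounded distance in $y$, so $|\omega(t)|\lesssim\langle y\rangle^{-p}$ uniformly in $t$. This gives convergence in every $L^r$ with $1\le r<\infty$, and convergence of the velocity in $H^1$. Part (i) follows.

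Each $H(t)$ pushes the area measure forward to $2\pi\,dy$, and so does the uniform limit $y_\infty$. Letting $n\to\infty$ in the second expression of \eqref{end} gives $\Omega(0)=(b'-\omega_\infty)\circ y_\infty$ almost everywhere. This is part (ii).
\end{proof}

\appendix
\section{Linear estimates for shear flows}

Let $Y_\infty$ belong to a configuration. In the coordinates $v=b_\infty(y)$, $z=x-tv$ we have $\Delta=\partial_z^2+(B\D)^2$, and $D_b=\partial_t+b_\infty\partial_x$ becomes $\partial_t$.

\subsection{The Biot--Savart law}

\begin{lemma}\label{ell}
If $\bar g=0$, then $\|\Delta^{-1}g\|_s\lesssim\jt^{-2}\|g\|_{s+4}$. This holds for any weight exponent $p\ge0$.
\end{lemma}
\begin{proof}
Let $\psi=\Delta^{-1}g$. Multiply the equation by $e^{-2\epsilon\langle v-v_0\rangle}\psi/B$, with $\epsilon$ small, and use Poincar\'e's inequality in $z$. The derivatives $\partial_z,\partial_v$ commute with $\D$. So, by induction, $\psi$ and $\D\psi$ are bounded by $g$ in weighted Sobolev norms of every order, uniformly in $t$. By the equation, so is $\D^2\psi$. We conclude from $t^2\partial_z^2=(\partial_v-\D)^2$ and Sobolev embedding.
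\end{proof}

\subsection{Bursts with prescribed total displacement}
In the next lemma, all functions are multiples of $e^{ikz}$ for a fixed $k\ne0$. The bounds hold in each Schwartz seminorm in $v$, with constants polynomial in $k$. The symbol $\|\cdot\|$ denotes a seminorm of sufficiently high order. No spectral assumption is made on $b_\infty$.

\begin{lemma}\label{burst}
Let $L\ge4$, let $h(z,v)$ be given, and let $F(t,z,v)$ be a vector field supported in $|t|\le L/2$. Put $K=\|h\|+\int\jt\|F\|dt$. Then there are $\chi$ and $P$ such that $\chi=0$ for $t\le-L$, $\chi=h$ for $t\ge L$, $P=0$ for $|t|\ge L$, and
\[
D_b\chi=O(K\jt^{-2}),\qquad D_b^2\nabla^\perp\chi+\nabla P=F+O(KL^{-2})\mathbf 1_{|t|\le L}.
\]
If $F=0$, then $P=O(K\jt^{-4})$.
\end{lemma}
\begin{proof}
Let $\chi_0$ be $h$ times a smooth function of $t$ which increases from $0$ to $1$ on $[-1,1]$. Then $D_b^2\nabla^\perp\chi_0=0$ for $|t|\ge1$. We first solve $\operatorname{curl}(D_b^2\nabla^\perp(\chi_0+\chi_1)-F)=0$ on the whole line. The associated quadratic form is
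\[
\iint\big(B|\partial_t\D\chi_1|^2+B^{-1}k^2|\partial_t\chi_1|^2\big)\,dvdt .
\]
For test functions, integration by parts gives $\|k\chi_1\|_{L^2}\le2\|\partial_t\D\chi_1\|_{L^2}$. So the form controls $\chi_1$ in $H^1_tL^2_v\subset L^\infty_tL^2_v$, and $\D\partial_t\chi_1$ in $L^2$. The source has size $K$ in $L^1_tL^2_v$. The Lax--Milgram lemma therefore gives a solution $\chi_1$. As in Step 1 of the proof of Lemma \ref{inv}, the same bounds hold with derivatives and weights in $v$.

Put $\varphi=\partial_t(\chi_0+\chi_1)$. Since $ikt=\partial_v-\D$, we have $\jt\varphi\in L^2_t$, and so $\varphi\in L^1_t$. The equation reads
\[
\partial_t\Delta\varphi=ikb_\infty''\varphi+\operatorname{curl}F .
\]
Hence $\Delta\varphi=O(K)$, and $\varphi=O(K\jt^{-2})$ by Lemma \ref{ell}. Since $k\ne0$, there is a pressure $P_1$ with $D_b^2\nabla^\perp(\chi_0+\chi_1)+\nabla P_1=F$. If $F=0$, then $\Delta P_1=2k^2B\varphi$, so $P_1=O(K\jt^{-4})$.

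Finally, $\chi_1=O(K\jt^{-1})$. Therefore $\nabla^\perp\chi_1=O(K)$ and $D_b\nabla^\perp\chi_1=O(K\jt^{-1})$. The functions $\chi=\chi_0+\phi(2t/L)\chi_1$ and $P=\phi(2t/L)P_1$ have the stated properties.
\end{proof}

\end{document}
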